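\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}

\title{Delocalization of Minimal Cutsets in Five-Dimensional\\ First Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study minimal cutsets in $\Z^5$ with i.i.d.\ capacities, or equivalently the zero temperature domain walls of the disordered Ising ferromagnet. Five is the predicted critical dimension for the roughening of these surfaces. We show that, for almost every slope and for arbitrarily weak disorder, the minimal cutset with planar boundary values over a box of side $L$ delocalizes. The proportion of it within a bounded distance of the plane tends to zero, and its mean displacement is at least $(\log L)^{1/7-o(1)}$. Some slopes have to be excluded, since Bassan, Gilboa, and Peled proved that the horizontal cutset is localized at weak disorder.
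\end{abstract}

\section{Introduction}
Kesten \cite{Kes} introduced minimal cutsets as a higher dimensional version of first passage percolation. The edges of $\Z^D$ carry i.i.d.\ capacities, and one looks for the surface of least total capacity that spans a given boundary. For $D=2$ these surfaces are geodesics. In any dimension they are the ground state domain walls of the Ising ferromagnet with random couplings. A basic question is whether a cutset with planar boundary values stays at a bounded distance from the plane.

The physics literature, starting with Huse and Henley \cite{HH} and Fisher \cite{Fis}, describes the cutset as an elastic surface in a random potential. Such a surface should be rough for $D<5$ and flat for $D>5$. In the critical dimension $D=5$ its height over a box of side $L$ should grow like $(\log L)^{0.208\ldots}$; see \cite{Fis,EN} and the discussion in \cite{DEHP}. On the lattice this description is expected to hold at typical slopes. At rational slopes the lattice itself can pin the surface \cite{EN}.

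The pinning is understood at weak disorder. Bovier and K\"ulske \cite{BK94} proved it for a solid-on-solid approximation with $D\ge4$, and showed in \cite{BK96} that it fails for $D=3$. For the cutsets themselves, Bassan, Gilboa, and Peled \cite{BGP} proved that the horizontal cutset is localized when $D\ge 4$ and the capacities are sufficiently concentrated.

Roughening in the critical dimension has been proved for real-valued height functions. The closest result to ours is that of Dembin, Elboim, Hadas, and Peled \cite{DEHP}, who consider the Dirichlet energy together with a short-range random potential. They show that five is the critical dimension, and bound the height there from below by a power of $\log\log L$. Related results for linear and for strongly correlated potentials are in \cite{DHP,DEP}. The model of \cite{DEHP} has an exact shear symmetry, which gives the cost of bending the surface. Lattice cutsets have no such symmetry.

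In this paper we prove that lattice cutsets in $\Z^5$ delocalize at almost every slope, and that their mean displacement grows at least like a power of $\log L$. We make no assumption on the limit shape or on the strength of the disorder. Our exponent $1/7$ is smaller than the predicted one, and we do not identify the exceptional slopes.

\subsection{Notation, main results, and ideas of the proof}
Each edge $e$ of $\Z^5$ has a capacity $\omega_e$. The capacities are i.i.d., with a lower semicontinuous density $p$ that vanishes outside an interval $[\omega_-,\omega_+]\subset(0,\infty)$. Any law on such an interval with a piecewise continuous density is allowed, for example the uniform law.

We write $x=(\bar x,x_5)\in\Z^4\times\Z$, and denote the unit vectors by $e_1,\dots,e_5$. For a \emph{slope} $v\in\R^4$ and $t\in\R$, let
\[
b(x):=x_5-v\cdot\bar x,\qquad P_t:=\{x\in\Z^5:b(x)>t\}.
\]
Let $B_L:=\{1,\dots,L\}^4$ and $\Lambda_L:=B_L\times\Z$. A set $U\subset\Z^5$ is \emph{$t$-admissible} if $U\triangle P_t$ is a finite subset of $\Lambda_L$. Its \emph{cutset} consists of the edges between $U$ and $U^c$ that have an endpoint in $\Lambda_L$, and its \emph{capacity} is the sum of $\omega_e$ over the cutset. Almost surely there is a unique $t$-admissible set $U_t$ of least capacity (see Lemma \ref{l:stack}). The \emph{minimal cutset} $\Gamma_L$ is the cutset of $U_0$; it has at least $L^4$ edges. We measure its displacement by the volume between it and the plane, per column:
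\[
h_L:=L^{-4}\,|U_0\triangle P_0| .
\]

\begin{theorem}\label{t:main}
For Lebesgue almost every $v\in\R^4$ the following hold.
\begin{enumerate}
\item[(i)] For every $r>0$,
\[
\lim_{L\to\infty}L^{-4}\,\E\big|\{e\in\Gamma_L: e\text{ has an endpoint }x\text{ with }|b(x)|\le r\}\big|=0 .
\]
\item[(ii)] For all large enough $L$ (depending on $v$ and $p$),
\[
\E h_L\ge\frac{(\log L)^{1/7}}{\log\log L}.
\]
\end{enumerate}
\end{theorem}
By \cite{BGP}, both conclusions fail at $v=0$ when the capacities are uniform on $[a,a+1]$ with $a$ large.

We deduce part (i) from a statement in infinite volume. A function $u:\Z^5\to\R$ is \emph{minimal on} $W\subset\Z^5$ if
\[
\sum_{\{x,y\}}\omega_{\{x,y\}}\big(|u'(x)-u'(y)|-|u(x)-u(y)|\big)\ge0
\]
whenever $u'$ differs from $u$ only on a finite subset of $W$. Here the sum is over edges. A \emph{corrector} of slope $v$ is a random function $\varphi:\Z^5\to\R$, defined jointly with $\omega$, such that the law of $(\omega,\varphi)$ is translation invariant and $b+\varphi$ is almost surely minimal on $\Z^5$. We assume no integrability, and $\varphi$ need not be a function of $\omega$. In periodic media correctors exist at every slope, and the level sets of $b+\varphi$ are the plane-like minimizers of Caffarelli and de la Llave \cite{CL,CT}.

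\begin{theorem}\label{t:corr}
For Lebesgue almost every $v\in\R^4$ there is no corrector of slope $v$.
\end{theorem}

We now describe the difficulty and the main steps. On a horizontal scale $R$, bending the surface by a unit height should cost an energy of order $R^2$, and the disorder also contributes $R^2$. Hence no single scale produces a large displacement, and one has to add up the contributions of about $\log L$ scales, as in Larkin's heuristic \cite{Lar}. Cutting and pasting surfaces along the boundary of a box costs $R^3$, which is far too much.

We work with all the parallel cutsets at once. They are ordered, and translation invariance gives their mean spacing; ordered families of parallel geodesics are used in this way in \cite{BSS,Zha}. The sets $U_t$ are the level sets of a minimizer of a convex functional, as in \cite{CT}. We put this functional on a torus and add a confining term of strength $\mu$, which selects the scale $\mu^{-1/2}$. The minimizer is then constant on finite \emph{plateaus}, which correspond to the static avalanches of the physics literature \cite{LMW}. The proof has three steps.

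First, the mean squared horizontal size of a plateau is $\mu^{-1}$ times a second derivative of the minimal energy in $v$. The energy is convex and Lipschitz in $v$, so for most slopes the plateaus have size $\mu^{-1/2}$. This replaces the shear symmetry. Second, an infinitesimal change of one capacity moves only the adjacent plateaus. This lets us compute the correlation of the height with a linear statistic of the disorder, in the spirit of the variance lower bounds of \cite{AW}. It follows that changing $\mu$ by a constant factor changes the height by a definite amount. Third, by convexity, the squares of these changes add up over the scales.

\section{Parallel cutsets and a confined problem on the torus}
\subsection{Preliminaries}
It suffices to treat slopes in $[-v_0,v_0]^4$ for a fixed $v_0$. The constants $C,c>0$ depend only on $p$ and $v_0$, and may change from line to line. Discarding a null set, we always assume that $v$ is \emph{generic}, meaning that $b(x)\neq0$ for all $x\in\Z^5\setminus\{0\}$. We write $\nabla_iu(x):=u(x+e_i)-u(x)$ and $\omega_i(x):=\omega_{\{x,x+e_i\}}$.

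\begin{lemma}\label{l:stack}
Almost surely $U_t$ is well defined for all $t$, and there is a bounded function $\varphi^L$ such that $U_t=\{b+\varphi^L>t\}$ for all $t$. The function $b+\varphi^L$ is minimal on $\Lambda_L$, and the law of $(\omega,\varphi^L)$ is invariant under translation by $e_5$. If $o$ is an independent uniform point of $B_L\times\{0\}$, then
\begin{equation}\label{e:stack}
\E|\varphi^L(o)|\le\E h_L+2,\qquad \sum_{i=1}^5\E|\nabla_i\varphi^L(o)|\le C .
\end{equation}
\end{lemma}
\begin{proof}
Let $U$ be $t$-admissible, with capacity at most that of $P_t$. Its cutset has at most $m\le CL^4$ edges. Among any $m+1$ horizontal layers far enough above the plane, one contains no edge of the cutset, so its part in $\Lambda_L$ lies in $U$. If $U$ differs from $P_t$ above this layer, then making them equal there lowers the capacity. The same holds below the plane. Thus a minimizer exists, and it agrees with $P_t$ outside a slab of deterministic width. The minimization inside $\Lambda_L$ depends on $t$ only through the trace of $P_t$ on the outer boundary of $\Lambda_L$, and this trace is piecewise constant and right continuous in $t$. Different $t$-admissible sets have different cutsets, so almost surely the minimizer is unique for all $t$.

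For $t<t'$, the set $U_t\cup U_{t'}$ is $t$-admissible and $U_t\cap U_{t'}$ is $t'$-admissible. The sum of their capacities is at most that of $U_t$ and $U_{t'}$. By uniqueness $U_{t'}\subset U_t$. Therefore $u(x):=\sup\{t:x\in U_t\}$ satisfies $U_t=\{u>t\}$, and $\varphi^L:=u-b$ is bounded. Minimality follows from the coarea formula
\begin{equation}\label{e:coarea}
|s-s'|=\int_\R|\one_{s>t}-\one_{s'>t}|\,dt .
\end{equation}
Invariance holds because $P_{t+1}=P_t+e_5$.

By \eqref{e:coarea} and this invariance, $L^4\,\E|\varphi^L(o)|=\int_0^1\E|U_t\triangle P_t|\,dt$. For $t\in[0,1]$ the ordering gives
\[
|U_t\triangle P_t|\le|U_0\triangle P_0|+|(U_0\setminus U_1)\cap\Lambda_L|+L^4 .
\]
The middle term equals $L^4+D_0-D_1$, where $D_t:=|U_t\setminus P_t|-|P_t\setminus U_t|$. Since $D_0$ and $D_1$ have the same law, the first bound in \eqref{e:stack} follows. In the same way, $L^4\sum_i\E|\nabla_iu(o)|$ is at most the expected size of the cutset of $U_t$, averaged over $t\in[0,1]$. This gives the second bound.
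\end{proof}

We next define the confined problem. It has an integer parameter $N$, always larger than a constant, and real parameters $H,\mu$ with
\begin{equation}\label{e:range}
2\le H\le\log N,\qquad N^{-1/6}\le\mu\le N^{-1/12}.
\end{equation}
The confining potential, and a function associated with it, are
\[
\rho(s):=H\sqrt{H^2+s^2}-H^2,\qquad \gamma(s):=\int_0^s\sqrt{\rho''(a)}\,da .
\]
We have $\rho''(s)=(1+s^2/H^2)^{-3/2}$. In particular $\gamma$ is bounded, and
\begin{equation}\label{e:rho}
0\le\rho(s)\le H|s|,\qquad|\rho'|\le H,\qquad|\rho'''|\le\frac{2}{H}\rho'',\qquad\int_\R\rho''=2H .
\end{equation}

Let $Q:=\{0,\dots,N-1\}^5$, and let $\partial Q$ be the set of its points with a neighbor outside $Q$. Let $\omega^N$ be the $N\Z^5$-periodic capacities with $\omega^N_i(x)=\omega_i(x)$ for $x\in Q$. For an $N\Z^5$-periodic function $\varphi$ we set
\[
\cE(\varphi):=\sum_{x\in Q}\sum_{i=1}^5\omega_i(x)\,|\nabla_i(b+\varphi)(x)|+\mu\sum_{x\in Q}\rho(\varphi(x)).
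\]
This functional is strictly convex and coercive. We denote its minimizer by $\varphi_\mu$, and let $u_\mu:=b+\varphi_\mu$. The joint law of $\omega^N$ and the functions $\varphi_\mu$ is translation invariant. From $\cE(\varphi_\mu)\le\cE(0)$ we get a constant $C_1\ge1$ with
\begin{equation}\label{e:tv}
\sum_{x\in Q}\sum_{i=1}^5|\nabla_iu_\mu(x)|\le C_1N^5 .
\end{equation}
We fix $M:=32C_1$.

A \emph{flow for} a function $u$ is an antisymmetric function $J$ on pairs of neighbors such that $|J(x,y)|$ is at most the capacity of $\{x,y\}$, and $J(x,y)$ equals this capacity whenever $u(y)>u(x)$. If $J,J'$ are flows for $u,u'$, with the same capacity on $\{x,y\}$, then
\begin{equation}\label{e:mono}
(u-u')(y)>(u-u')(x)\quad\Longrightarrow\quad J(x,y)\ge J'(x,y).
\end{equation}
The first order condition for $\cE$ says that there is a periodic flow $J_\mu$ for $u_\mu$, with capacities $\omega^N$, such that
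\begin{equation}\label{e:EL}
\sum_{y\sim x}J_\mu(x,y)=\mu\rho'(\varphi_\mu(x))\qquad\text{for all }x\in\Z^5 .
\end{equation}
The next two lemmas follow from \eqref{e:mono} and \eqref{e:EL} by summation by parts.

\begin{lemma}\label{l:comp}
Suppose that $b+\varphi^*$ is minimal on $Q$, and let $\Delta:=\varphi_\mu-\varphi^*$. For every nondecreasing $\theta:\R\to\R$,
\[
\mu\sum_{x\in Q}\rho'(\varphi_\mu(x))\,\theta(\Delta(x))\le C\sum_{x\in\partial Q}|\theta(\Delta(x))| .
\]
\end{lemma}
\begin{proof}
By minimality there is a flow $J^*$ for $b+\varphi^*$, with capacities $\omega$, such that $\sum_{y\sim x}J^*(x,y)=0$ for $x\in Q$. So the left side equals $\sum_{x\in Q}\sum_{y\sim x}(J_\mu-J^*)(x,y)\,\theta(\Delta(x))$. An edge $\{x,y\}$ inside $Q$ contributes $(J_\mu-J^*)(x,y)\big(\theta(\Delta(x))-\theta(\Delta(y))\big)$, which is nonpositive by \eqref{e:mono}. An edge leaving $Q$ from $x$ contributes at most $2\omega_+|\theta(\Delta(x))|$.
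\end{proof}

\begin{lemma}\label{l:tele}
We have
\[
\E\big[\big(\gamma(\varphi_\mu(0))-\gamma(\varphi_{M\mu}(0))\big)^2\big]\le(M-1)\big(\E\rho(\varphi_\mu(0))-\E\rho(\varphi_{M\mu}(0))\big).
\]
\end{lemma}
\begin{proof}
Let $\Delta:=\varphi_\mu-\varphi_{M\mu}$. The same summation by parts, now on the torus, gives $\sum_Q\big(\rho'(\varphi_\mu)-M\rho'(\varphi_{M\mu})\big)\Delta\le0$. Using this and the convexity of $\rho$,
\[
\sum_Q\big(\rho'(\varphi_\mu)-\rho'(\varphi_{M\mu})\big)\Delta\le(M-1)\sum_Q\rho'(\varphi_{M\mu})\Delta\le(M-1)\sum_Q\big(\rho(\varphi_\mu)-\rho(\varphi_{M\mu})\big).
\]
By Cauchy--Schwarz, $(\gamma(s)-\gamma(s'))^2\le(\rho'(s)-\rho'(s'))(s-s')$. Taking expectations finishes the proof.
\end{proof}

We also need a crude deterministic bound.
\begin{lemma}\label{l:sup}
For all capacities in $[\omega_-,\omega_+]$ and all $x$, we have $|\varphi_\mu(x)|\le\mu^{-2}$.
\end{lemma}

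The \emph{plateau} $A(x)\subset\Z^5$ is the connected component of $x$ in $\{y:u_\mu(y)=u_\mu(x)\}$. Since $v$ is generic, $u_\mu(y+Nm)=u_\mu(y)+Nb(m)\ne u_\mu(y)$ for $m\in\Z^5\setminus\{0\}$. So a plateau projects injectively to the torus, and is finite. The weights
\[
\pi(x):=\frac{\rho''(\varphi_\mu(x))}{\sum_{y\in A(x)}\rho''(\varphi_\mu(y))}
\]
sum to one on each plateau. We measure the horizontal size of the plateaus by
\[
K_\mu(v):=\mu\,\E\Big[\pi(0)\sum_{y\in A(0)}\rho''(\varphi_\mu(y))\,|\bar y|^2\Big],
\]
where $|\cdot|$ is the Euclidean norm. This quantity also depends on $N$ and $H$.

\begin{lemma}\label{l:diff}
(a) We have $\int_{[-v_0,v_0]^4}K_\mu(v)\,dv\le C$.

(b) Let $e$ be an edge of the torus $(\Z/N\Z)^5$. Then $\varphi_\mu(0)$ is a Lipschitz function of the capacity $\omega^N_e\in[\omega_-,\omega_+]$. For almost every value of this capacity,
\[
\rho''(\varphi_\mu(0))\,\frac{\partial\varphi_\mu(0)}{\partial\omega^N_e}=\frac{\pi(0)}{\mu}\sum_{(y,y')}\sgn\big(u_\mu(y')-u_\mu(y)\big),
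\]
where the sum is over $y\in A(0)$ and $y'\sim y$ such that $\{y,y'\}$ projects to $e$, and $\sgn0=0$.
\end{lemma}
Lemmas \ref{l:sup} and \ref{l:diff} are proved in the appendix.

\subsection{Proof of the main results: summing over scales}
The main estimate says that each scale contributes an amount that does not depend on $\mu$.

\begin{proposition}\label{p:scale}
Suppose that \eqref{e:range} holds for both $\mu$ and $M\mu$, and let $1\le K\le\log N$. If
\[
K_\mu(v)\le K,\qquad K_{M\mu}(v)\le K,\qquad\PP[|\varphi_\mu(0)|\le H/2]\ge\tfrac12,
\]
then
\[
\E\big[\big(\gamma(\varphi_\mu(0))-\gamma(\varphi_{M\mu}(0))\big)^2\big]\ge cK^{-2}H^{-5}.
\]
\end{proposition}
We prove this in the next subsection, and first derive the theorems from it.

\begin{proof}[Proof of Theorem \ref{t:main}(ii)]
For large $k$ take $N=N_k:=2^{2^k}$ and $H:=(\log N)^{1/7}k^{-2/3}$. Let $\mu_j:=M^jN^{-1/6}$ for $0\le j\le n$, where $n$ is the largest index with $\mu_n\le N^{-1/12}$. Then $n\ge c\log N$. By Lemma \ref{l:diff}(a), the set of slopes with $\sum_{j=0}^nK_{\mu_j}(v)>k^2n$ has measure at most $Ck^{-2}$. By Borel--Cantelli, almost every $v$ lies outside this set for all large $k$. We fix such $v$ and $k$. At least $n/2$ of the indices $0\le j<n$ then satisfy
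\begin{equation}\label{e:goodj}
K_{\mu_j}(v),\ K_{\mu_{j+1}}(v)\le4k^2 .
\end{equation}

Let $2N_k\le L<2N_{k+1}$ and $\eta:=1/400$. We claim that $\E h_L+2>\eta H$ if $k$ is large. Since $\log N\ge c\log L$ and $k\le C\log\log L$, this implies the theorem.

Suppose that the claim fails. Choose $a$ uniformly among the vectors in $\Z^4\times\{0\}$ with $Q+a\subset\Lambda_L$; there are at least $(L/2)^4$ of them. Translate $(\omega,\varphi^L)$ by $-a$, and call the result $(\omega,\varphi^*)$. The capacities are still i.i.d., and $b+\varphi^*$ is minimal on $Q$. By Lemma \ref{l:stack}, $\E|\varphi^*(x)|\le16\eta H$ for each $x\in Q$.

We apply Lemma \ref{l:comp} with $\theta(s)=s$, and use $\rho(\varphi_\mu)-\rho(\varphi^*)\le\rho'(\varphi_\mu)\Delta$. Together with \eqref{e:rho} and Lemma \ref{l:sup}, this gives, for each $\mu=\mu_j$,
\begin{equation}\label{e:budget}
\E\rho(\varphi_\mu(0))\le16\eta H^2+\frac{C(\mu^{-2}+H)}{\mu N}\le17\eta H^2 .
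\end{equation}
Since $\rho(H/2)\ge H^2/9$, we get $\PP[|\varphi_\mu(0)|>H/2]\le153\eta<1/2$. So Proposition \ref{p:scale} applies with $K=4k^2$ at each index satisfying \eqref{e:goodj}. Summing Lemma \ref{l:tele} over $0\le j<n$ and using \eqref{e:budget}, we obtain
\[
c\,n\,k^{-4}H^{-5}\le(M-1)\,\E\rho(\varphi_{\mu_0}(0))\le CH^2 .
\]
Thus $H^7\ge ck^{-4}\log N$. For large $k$ this contradicts $H^7=k^{-14/3}\log N$.
\end{proof}

A corrector need not be integrable, so for Theorem \ref{t:corr} the bound \eqref{e:budget} is not available. We show instead that a corrector would force $\varphi_\mu$ and $\varphi_{M\mu}$ to have the same limit. This is a version of the usual monotonicity argument for the convergence of regularized convex problems.

\begin{proof}[Proof of Theorem \ref{t:corr}]
Let $\mu_1:=N^{-1/6}$ and $\mu_2:=M\mu_1$. By Lemma \ref{l:diff}(a) and Fatou's lemma, almost every $v$ satisfies
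\begin{equation}\label{e:fatou}
\liminf_{N\to\infty}\big(K_{\mu_1}(v)+K_{\mu_2}(v)\big)<\infty\qquad\text{for every integer }H\ge2 .
\end{equation}
Fix such a $v$, and let $o$ be an independent uniform point of $Q$. For any corrector $\varphi^*$, any fixed $H$, and any bounded nondecreasing $\theta$, Lemma \ref{l:comp} gives
\begin{equation}\label{e:vi}
\limsup_{N\to\infty}\E\big[\rho'(\varphi_{\mu_i}(o))\,\theta\big(\varphi_{\mu_i}(o)-\varphi^*(o)\big)\big]\le0,\qquad i=1,2 .
\end{equation}

Suppose that a corrector $\varphi^*$ exists. We first prove tightness. Let $r\ge H/4$, so that $\rho'(2r)\ge H/3$. For real $s,s^*$,
\[
\rho'(s)\one_{s-s^*>r}\ge\tfrac H3\big(\one_{s>2r}-\one_{s^*>r}\big)-H\one_{s^*<-r}.
\]
We use \eqref{e:vi} with $\theta=\one_{(r,\infty)}$, and symmetrically with $\theta=-\one_{(-\infty,-r)}$. This gives
\begin{equation}\label{e:tight}
\limsup_{N\to\infty}\PP[|\varphi_{\mu_i}(0)|>2r]\le4\,\PP[|\varphi^*(0)|>r].
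\end{equation}
Now fix an integer $H\ge2$ with $\PP[|\varphi^*(0)|>H/4]\le1/10$. By \eqref{e:fatou}, \eqref{e:tight} and Proposition \ref{p:scale}, along a sequence $N\to\infty$ we have
\begin{equation}\label{e:apart}
\inf_N\E\big[\big(\gamma(\varphi_{\mu_1}(0))-\gamma(\varphi_{\mu_2}(0))\big)^2\big]>0 .
\end{equation}

By \eqref{e:tight}, along a further subsequence the triple $(\omega,\varphi_{\mu_1},\varphi_{\mu_2})$, translated by $-o$, converges in law in the product topology. Its limit $(\omega,\psi_1,\psi_2)$ is translation invariant. Adding a finitely supported function $w$ to $\varphi_{\mu_i}$ on the torus changes the confining term by at most $\mu_iH\sum|w|$, which tends to zero. Hence $b+\psi_i$ is minimal on $\Z^5$, and both $\psi_1$ and $\psi_2$ are correctors. As $\gamma$ is bounded and continuous, \eqref{e:apart} implies that $\PP[\psi_1(0)\ne\psi_2(0)]>0$.

Let $\kappa_i(\omega,\cdot)$ be the conditional law of $\psi_i(0)$ given $\omega$. We apply \eqref{e:vi} with $i=1$, with $\theta=\tanh$, and with $(\omega,\varphi^*)$ distributed as $(\omega,\psi_2)$. Since $\varphi_{\mu_1}$ is a function of $\omega$, the expectation in \eqref{e:vi} equals $\E F(\omega(\cdot+o),\varphi_{\mu_1}(o))$, where
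\[
F(\omega,s):=\rho'(s)\int\tanh(s-s')\,\kappa_2(\omega,ds').
\]
The function $F$ is bounded, measurable in $\omega$, and uniformly Lipschitz in $s$. The law of $\omega(\cdot+o)$ does not depend on $N$, and bounded measurable functions of it can be approximated in $L^1$ by continuous ones. So we may pass to the limit, and get
\[
\E\iint\rho'(s)\tanh(s-s')\,\kappa_1(\omega,ds)\,\kappa_2(\omega,ds')\le0 .
\]
The same inequality holds with the indices $1$ and $2$ exchanged. Adding the two,
\[
\E\iint\big(\rho'(s)-\rho'(s')\big)\tanh(s-s')\,\kappa_1(\omega,ds)\,\kappa_2(\omega,ds')\le0 .
\]
The integrand is positive unless $s=s'$. Therefore $\kappa_1(\omega,\cdot)$ and $\kappa_2(\omega,\cdot)$ are almost surely the same point mass. Thus $\psi_1(0)=\psi_2(0)$ almost surely, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(i)]
Suppose that (i) fails for some $v$ and $r$. We construct a corrector of slope $v$, which suffices by Theorem \ref{t:corr}. Let $u:=b+\varphi^L$. If $\{x,x+e_i\}$ is one of the edges counted in (i), then $|b(x)|\le r+C$ and $|u(x)|\le|\nabla_iu(x)|$. Hence
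\[
|\varphi^L(x)|\le r+C+|\nabla_i\varphi^L(x)| .
\]
Each column has boundedly many points with $|b(x)|\le r+C$, and only $O(L^3)$ of the counted edges have $x\notin\Lambda_L$. Let $o$ be as in Lemma \ref{l:stack}. By invariance under $e_5$, along a sequence $L\to\infty$ the displayed inequality holds at $x=o$, for some $i$, with probability bounded below. By \eqref{e:stack} and Markov's inequality there are $r',\delta>0$ with $\PP[|\varphi^L(o)|\le r']\ge\delta$ along this sequence.

Regard $\varphi^L$ as taking values in $[-\infty,\infty]$. Its gradients near $o$ are tight by \eqref{e:stack}. Translate $\omega$, $\varphi^L$ and its gradients by $-o$, and take a subsequential limit in law. The limit is translation invariant. The limiting function $\psi$ is finite either everywhere or nowhere, and it is finite with probability at least $\delta$. On this event $b+\psi$ is minimal on $\Z^5$, since minimality is a closed condition on the gradients. Conditioning on this invariant event does not change the law of $\omega$, by ergodicity. So the conditioned $\psi$ is a corrector.
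\end{proof}

\subsection{The contribution of one scale}
In this subsection we prove Proposition \ref{p:scale}. We use an integration by parts formula for the capacities, whose weight is close to one on most edges of the cutsets. Its proof is in the appendix.

\begin{lemma}\label{l:ibp}
There are functions $g:\R\to\R$ and $T:\R\to[0,1]$, depending only on $p$ and $v_0$, such that $\E g(\omega_e)=0$, $\E g(\omega_e)^2\le C$, and
\begin{equation}\label{e:ibp}
\E[g(\omega_e)F(\omega_e)]=\E[T(\omega_e)F'(\omega_e)]
\end{equation}
for every Lipschitz function $F$. Moreover, under \eqref{e:range},
\begin{equation}\label{e:bad}
\E\big[(1-T(\omega_5(0)))\,|\nabla_5u_\mu(0)|\big]\le\tfrac14 .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:scale}]
Let $R:=(C_2KH/\mu)^{1/2}$, where the constant $C_2\ge1$ is chosen below. For large $N$ we have $R^2\le N^{1/5}$. Let $\Psi$ be the continuous odd function with $\Psi(s)=-s/H$ on $[0,H]$ that is affine on $[H,(M+1)H]$ and vanishes on $[(M+1)H,\infty)$. We define
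\[
X(a):=\sum_{z\in\Z^5:\,|\bar z|\le R}\Psi(a-b(z))\,g(\omega^N_5(z)),\qquad
Y_\lambda:=\int_0^{\varphi_\lambda(0)}\rho''(a)X(a)\,da ,
\]
for $a\in\R$ and $\lambda\in\{\mu,M\mu\}$. We will bound $\E[Y_\mu-Y_{M\mu}]$ from both sides.

Grouping the terms by their class modulo $N\Z^5$, we write
\[
X(a)=\sum_{z\in Q}W(a,z)\,g(\omega_5(z)),\qquad W(a,z):=\sum_{z'\in z+N\Z^5}\one_{|\bar z'|\le R}\,\Psi(a-b(z')).
\]
Since $R$ and $(M+1)H$ are less than $N/2$, the sum defining $W(a,z)$ has at most one nonzero term.

\medskip\noindent\emph{Step 1: the upper bound.}
For each $a$, at most $CR^4H$ of the coefficients $W(a,z)$, $z\in Q$, are nonzero. This is where we use that the cutset is four-dimensional. As $|\Psi|\le1$ and $|\Psi'|\le1/H$, independence gives
\[
\E X(a)^2\le CR^4H,\qquad\E X'(a)^2\le CR^4/H
\]
for almost every $a$. For each realization $X$ is bounded and Lipschitz, and $\rho''$ vanishes at infinity. So by \eqref{e:rho},
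\[
\E\sup_a\rho''(a)X(a)^2\le\E\int_\R\big|(\rho''X^2)'\big|\le\int_\R\rho''\,\E\Big[\frac2HX^2+2|XX'|\Big]\le CR^4H .
\]
Also $|Y_\mu-Y_{M\mu}|\le|\gamma(\varphi_\mu(0))-\gamma(\varphi_{M\mu}(0))|\cdot\sup_a\sqrt{\rho''(a)}\,|X(a)|$. By Cauchy--Schwarz,
\begin{equation}\label{e:upper}
\big(\E[Y_\mu-Y_{M\mu}]\big)^2\le CR^4H\;\E\big[\big(\gamma(\varphi_\mu(0))-\gamma(\varphi_{M\mu}(0))\big)^2\big].
\end{equation}

\medskip\noindent\emph{Step 2: the mean of $Y_\lambda$.}
Let $I_\lambda$ be the interval with endpoints $u_\lambda(0)$ and $u_\lambda(e_5)$. We claim that
\begin{equation}\label{e:mean}
\big|\lambda\,\E Y_\lambda-m_\lambda\big|\le\frac{CK}{\lambda R^2},\qquad\text{where }m_\lambda:=-\E\Big[T(\omega_5(0))\int_{I_\lambda}\Psi'(a)\,da\Big].
\end{equation}
In this step we write $\varphi=\varphi_\lambda$ and $u=u_\lambda$, and $A,\pi$ refer to this $u$. Set
\[
S(z):=T(\omega^N_5(z))\,\sgn\nabla_5u(z).
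\]
For each $z\in Q$ we apply \eqref{e:ibp} to $\int_0^{\varphi(0)}\rho''(a)W(a,z)\,da$, as a function of $\omega_5(z)$. We then use Lemma \ref{l:diff}(b) and sum over $z$. Each $y\in A(0)$ contributes through its two vertical edges, and we obtain
\begin{equation}\label{e:exact}
\lambda\,\E Y_\lambda=\E\Big[\pi(0)\sum_{y\in A(0)}\Big(S(y)W(\varphi(0),y)-S(y-e_5)W(\varphi(0),y-e_5)\Big)\Big].
\end{equation}

Let $y\in A(0)$, and let $z=y-je_5$ with $j\in\{0,1\}$. Since $\varphi(0)=u(0)=u(y)$, we have $\varphi(0)-b(z)=\varphi(y)+j$. We show that
\begin{equation}\label{e:error}
\big|W(\varphi(0),z)-\Psi(\varphi(y)+j)\big|\le C\rho''(\varphi(y))\,|\bar y|^2/R^2 .
\end{equation}
The term $z'=z$ of $W(\varphi(0),z)$ differs from $\Psi(\varphi(y)+j)$ only if $|\bar y|>R$ and $|\varphi(y)|\le(M+2)H$. In that case $\rho''(\varphi(y))\ge c$, so the difference is bounded as in \eqref{e:error}. Now suppose that a term $z'\neq z$ is nonzero. If $\bar z'=\bar z$, then $|\varphi(0)-b(z')|\ge N-\lambda^{-2}-1>(M+1)H$ by Lemma \ref{l:sup}, which is impossible. Hence $|\bar y|\ge N-R\ge N/2$. Lemma \ref{l:sup} also gives $\rho''(\varphi(y))\ge c\lambda^6\ge c/N$. So $\rho''(\varphi(y))|\bar y|^2/R^2\ge1$, and \eqref{e:error} follows.

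We replace each $W$ in \eqref{e:exact} by the corresponding value of $\Psi$. By \eqref{e:error} and the definition of $K_\lambda(v)$, the error is at most $CK/(\lambda R^2)$. What remains is
\[
\E\Big[\pi(0)\sum_{y\in A(0)}G(y)\Big],\qquad G(y):=S(y)\Psi(\varphi(y))-S(y-e_5)\Psi(\varphi(y)+1).
\]
Translating the term of $y$ by $-y$, we see that this equals $\E\big[G(0)\sum_{x\in A(0)}\pi(x)\big]=\E G(0)$. Next we translate the second term of $G(0)$ by $e_5$, and use $\varphi(e_5)+1=u(e_5)$. This gives
\[
\E G(0)=\E\big[S(0)\big(\Psi(u(0))-\Psi(u(e_5))\big)\big]=m_\lambda ,
\]
which proves \eqref{e:mean}.

\medskip\noindent\emph{Step 3: the lower bound.}
By \eqref{e:tv}, the length of $I_\lambda$ has mean at most $C_1$. So $m_{M\mu}\le C_1/H$.

To bound $m_\mu$ from below, let $q(s):=\max\{-H,\min\{s,H\}\}$. By translation invariance and $H\ge2$,
\[
\E\big|I_\mu\cap[-H,H]\big|\ge\E\big[q(u_\mu(e_5))-q(u_\mu(0))\big]=\E\big[q(\varphi_\mu(0)+1)-q(\varphi_\mu(0))\big]\ge\PP[|\varphi_\mu(0)|\le H/2].
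\]
The last probability is at least $1/2$. By \eqref{e:bad}, we get $\E\big[T(\omega_5(0))\,|I_\mu\cap[-H,H]|\big]\ge1/4$. Now $-\Psi'$ equals $1/H$ on $[-H,H]$, and is at least $-1/(MH)$ elsewhere. Therefore $m_\mu\ge\frac1{4H}-\frac{C_1}{MH}$. By \eqref{e:mean} and $M=32C_1$,
\[
\E[Y_\mu-Y_{M\mu}]\ge\frac1{\mu H}\Big(\frac14-\frac1{32}-\frac1{32}\Big)-\frac{CK}{\mu^2R^2}=\frac1{\mu H}\Big(\frac3{16}-\frac C{C_2}\Big).
\]
The constant $C$ here does not depend on $C_2$, so we can fix $C_2$ to make the right side at least $1/(8\mu H)$. Then \eqref{e:upper} yields
\[
\E\big[\big(\gamma(\varphi_\mu(0))-\gamma(\varphi_{M\mu}(0))\big)^2\big]\ge\frac{c}{\mu^2H^3R^4}=\frac{c}{C_2^2K^2H^5}. \qedhere
\]
\end{proof}

\appendix
\section{A priori bounds and derivatives of the minimizer}
Here we prove Lemmas \ref{l:sup}, \ref{l:diff} and \ref{l:ibp}. We write $\varphi,u,J$ for $\varphi_\mu,u_\mu,J_\mu$. Summing \eqref{e:EL} over a finite set $W\subset\Z^5$ gives
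\begin{equation}\label{e:flux}
\mu\sum_{x\in W}\rho'(\varphi(x))=\sum_{x\in W,\ y\notin W,\ y\sim x}J(x,y).
\end{equation}

\subsection{The uniform bound}
\begin{proof}[Proof of Lemma \ref{l:sup}]
The argument is the same at each point and for each sign, so suppose that $\varphi(0)>\mu^{-2}$. Let $W_r:=\{x\in[-r,r]^5:u(x)\ge u(0)\}$. For $r\le c\mu^{-2}$ and $x\in W_r$ we have $\varphi(x)\ge\varphi(0)-Cr\ge H$, so $\rho'(\varphi(x))\ge1$. In \eqref{e:flux} for $W_r$, the terms with $u(y)<u(0)$ are negative. The others have $y\in W_{r+1}\setminus W_r$, and each such $y$ appears at most once. Hence
\[
\mu|W_r|\le\omega_+\big(|W_{r+1}|-|W_r|\big).
\]
It follows that $(1+\mu/\omega_+)^r\le|W_r|\le(2r+1)^5$ for $r=\lfloor c\mu^{-2}\rfloor$. This is false for small $\mu$.
\end{proof}

\subsection{Plateaus}
\begin{proof}[Proof of Lemma \ref{l:diff}]
The \emph{pattern} of the minimizer is the collection of signs $\sgn\nabla_iu(x)$, for $x\in Q$ and $1\le i\le5$. There are finitely many patterns, and the pattern determines the plateaus. By \eqref{e:flux}, the value $t_A$ of $u$ on a plateau $A$ solves
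\begin{equation}\label{e:plateau}
\mu\sum_{y\in A}\rho'(t_A-b(y))=\sum_{y\in A}\sum_{y'\sim y}\omega^N_{\{y,y'\}}\sgn\big(u(y')-u(y)\big).
\end{equation}
When one real parameter varies, all but countably many of its values are accumulation points of values with the same pattern.

(b) By Lemma \ref{l:sup}, all minimizers lie in a fixed cube, on which $\cE$ is uniformly convex. A change of the capacities changes $\cE$ by a function whose Lipschitz constant is at most proportional to the size of the change. So the minimizer is a Lipschitz function of the capacities. Take a value of $\omega^N_e$ at which it is differentiable, and which is an accumulation point as above. We differentiate \eqref{e:plateau} for $A=A(0)$, where $t_A=\varphi(0)$, along values with the same pattern. This gives the stated formula.

(a) Fix the capacities, and let $E(v):=\min\cE$. Since $\cE$ is jointly convex in $(\varphi,v)$, the function $E$ is convex. It is also $\omega_+N^5$-Lipschitz in each $v_i$. So on each line parallel to the $i$-th axis it has a second order Taylor expansion at almost every point, and
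\begin{equation}\label{e:curv}
\int\partial_i^2E\,dv_i\le2\omega_+N^5 .
\end{equation}

Now fix a pattern that occurs at a generic slope. Let $\mathcal A$ contain one plateau from each class modulo $N\Z^5$. Consider periodic functions of the form $\varphi(y)=t_A-b(y)$ for $y\in A\in\mathcal A$, and in $\cE$ replace each $|\nabla_iu(x)|$ by $\nabla_iu(x)$ times its sign in the pattern. The result has the form
\[
\ell\big((t_A),v\big)+\mu\sum_{A\in\mathcal A}\sum_{y\in A}\rho(t_A-y_5+v\cdot\bar y),
\]
with $\ell$ affine. It is strictly convex in $(t_A)$, and its critical point equations are \eqref{e:plateau}. Hence its minimum $\widehat E(v)$ over $(t_A)$ equals $E(v)$ at every slope with this pattern. By the implicit function theorem, $\widehat E$ is smooth near such a slope. At that slope $\partial_it_A=-\sum_{x\in A}\pi(x)x_i$, and
\[
\partial_i^2\widehat E=\mu\sum_{A\in\mathcal A}\sum_{y\in A}\rho''(\varphi(y))\Big(y_i-\sum_{x\in A}\pi(x)x_i\Big)^2=\frac\mu2\sum_{A\in\mathcal A}\sum_{x,y\in A}\pi(x)\,\rho''(\varphi(y))\,(y_i-x_i)^2 .
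\]
Two second order Taylor expansions at a point coincide if the functions agree along a sequence of other points converging to it. So for almost every $v$,
\[
\sum_{i=1}^4\partial_i^2E(v)=\frac\mu2\sum_{x\in Q}\pi(x)\sum_{y\in A(x)}\rho''(\varphi(y))\,|\bar y-\bar x|^2 .
\]
The right side has expectation $N^5K_\mu(v)/2$. We conclude by \eqref{e:curv} and Fubini's theorem.
\end{proof}

\subsection{Edges with exceptional capacities}
The proof of \eqref{e:bad} is a standard lattice animal argument.

\begin{proof}[Proof of Lemma \ref{l:ibp}]
Let $\delta:=1/(8C_1)$ and $\varepsilon:=e^{-13/\delta}$. Since $p$ is lower semicontinuous, there is a compactly supported $C^1$ function $\zeta$ with $\zeta^2\le p$ and $\int\zeta^2\ge1-\varepsilon$. On $\{p>0\}$ we set $T:=\zeta^2/p$ and $g:=-(\zeta^2)'/p$, and elsewhere we set both to zero. Then $\E g(\omega_e)=0$ and $\E g(\omega_e)^2\le4\int(\zeta')^2$. Integration by parts gives \eqref{e:ibp}.

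Let $\beta_e:=1-T(\omega^N_e)\in[0,1]$, so that $\E\beta_e\le\varepsilon$. Call two edges \emph{adjacent} if they lie on a common unit square. Each edge is adjacent to $24$ others, so at most $70^k$ connected sets of $k$ edges contain a given edge. Let $m:=\lceil\log N\rceil$. A connected set $\Gamma$ of $k\le25m$ edges projects injectively to the torus, and hence
\[
\PP\Big[\sum_{e\in\Gamma}\beta_e>\delta k\Big]\le\big(e^{-13}(1+\varepsilon e^{13/\delta})\big)^k=(2e^{-13})^k .
\]
As $140e^{-13}<e^{-7}$, a union bound shows that, with probability at least $1-CN^{-2}$,
\begin{equation}\label{e:animal}
\sum_{e\in\Gamma}\beta_e\le\delta|\Gamma|
\end{equation}
for all connected $\Gamma$ with $m\le|\Gamma|\le25m$. Any larger finite connected set can be partitioned into connected sets of these sizes, by cutting a spanning tree. So on this event \eqref{e:animal} holds for all finite connected $\Gamma$ with $|\Gamma|\ge m$.

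Let $\Sigma_t$ be the set of edges between $\{u>t\}$ and its complement. We claim that each connected component $\Gamma$ of $\Sigma_t$ has at least $m$ edges. A unit square contains an even number of edges of $\Sigma_t$, all in one component. So $\Gamma$ meets each unit square, and hence each cycle, in an even number of edges. Thus $\Gamma$ is the edge boundary of a set $W$. If $|\Gamma|<m$, we may take $W$ finite and nonempty, with $|W|\le Cm^5$. Let $W'$ be a nonempty one of the sets $W\cap\{u>t\}$ and $W\cap\{u\le t\}$. Every edge leaving $W'$ is in $\Sigma_t$, and $J$ has the same sign on all of them. By \eqref{e:flux}, $\omega_-\le C\mu Hm^5$. This is false for large $N$, and the claim follows.

Let $\mathcal Q_k$ be the set of edges $\{x,x+e_i\}$ with $x\in[0,kN)^5$. Let $\mathcal Q_k'\subset\mathcal Q_k$ consist of those within distance $Cm$ of the boundary of this cube. By the claim, each component of $\Sigma_t\cap\mathcal Q_k$ with fewer than $m$ edges lies in $\mathcal Q_k'$. So on the event \eqref{e:animal},
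\[
\sum_{e\in\Sigma_t\cap\mathcal Q_k}\beta_e\le\delta\,|\Sigma_t\cap\mathcal Q_k|+|\Sigma_t\cap\mathcal Q_k'| .
\]
We integrate over $t$ using \eqref{e:coarea}, divide by $(kN)^5$, and let $k\to\infty$. By periodicity and \eqref{e:tv},
\[
N^{-5}\sum_{x\in Q}\big(1-T(\omega_5(x))\big)|\nabla_5u(x)|\le\delta C_1=\tfrac18 .
\]
Off this event the left side is still at most $C_1$. Taking expectations gives \eqref{e:bad} for large $N$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} M. Aizenman and J. Wehr, \emph{Rounding effects of quenched randomness on first-order phase transitions}, Comm. Math. Phys. 130 (1990).
\bibitem{BGP} M. Bassan, S. Gilboa, and R. Peled, \emph{Non-constant ground configurations in the disordered ferromagnet}, arXiv:2309.06437.
\bibitem{BSS} R. Basu, S. Sarkar, and A. Sly, \emph{Coalescence of geodesics in exactly solvable models of last passage percolation}, J. Math. Phys. 60 (2019).
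\bibitem{BK94} A. Bovier and C. K\"ulske, \emph{A rigorous renormalization group method for interfaces in random media}, Rev. Math. Phys. 6 (1994).
\bibitem{BK96} A. Bovier and C. K\"ulske, \emph{There are no nice interfaces in $(2+1)$-dimensional SOS models in random media}, J. Stat. Phys. 83 (1996).
\bibitem{CL} L. Caffarelli and R. de la Llave, \emph{Planelike minimizers in periodic media}, Comm. Pure Appl. Math. 54 (2001).
\bibitem{CT} A. Chambolle and G. Thouroude, \emph{Homogenization of interfacial energies and construction of plane-like minimizers in periodic media through a cell problem}, Netw. Heterog. Media 4 (2009).
\bibitem{DHP} P. Dario, M. Harel, and R. Peled, \emph{Random-field random surfaces}, Probab. Theory Related Fields 186 (2023).
\bibitem{DEHP} B. Dembin, D. Elboim, D. Hadas, and R. Peled, \emph{Minimal surfaces in random environment}, preprint (2024).
\bibitem{DEP} B. Dembin, D. Elboim, and R. Peled, \emph{Minimal surfaces in strongly correlated random environments}, preprint (2025).
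\bibitem{EN} T. Emig and T. Nattermann, \emph{Roughening transition of interfaces in disordered systems}, Phys. Rev. Lett. 81 (1998).
\bibitem{Fis} D. S. Fisher, \emph{Interface fluctuations in disordered systems: $5-\epsilon$ expansion and failure of dimensional reduction}, Phys. Rev. Lett. 56 (1986).
\bibitem{HH} D. A. Huse and C. L. Henley, \emph{Pinning and roughening of domain walls in Ising systems due to random impurities}, Phys. Rev. Lett. 54 (1985).
\bibitem{Kes} H. Kesten, \emph{Surfaces with minimal random weights and maximal flows: a higher dimensional version of first-passage percolation}, Illinois J. Math. 31 (1987).
\bibitem{Lar} A. I. Larkin, \emph{Effect of inhomogeneities on the structure of the mixed state of superconductors}, Sov. Phys. JETP 31 (1970).
\bibitem{LMW} P. Le Doussal, A. A. Middleton, and K. J. Wiese, \emph{Statistics of static avalanches in a random pinning landscape}, Phys. Rev. E 79 (2009).
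\bibitem{Zha} L. Zhang, \emph{Optimal exponent for coalescence of finite geodesics in exponential last passage percolation}, Electron. Commun. Probab. 25 (2020).
\end{thebibliography}

\end{document}
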